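\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2cm,top=3cm,bottom=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
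\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question*}{Question}

\title{Every Artin-Tits group is exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated Artin-Tits group acts on a building, and hence on a finite-dimensional CAT(0) complex, in such a way that a subgroup has a fixed point if and only if it lies in a spherical parabolic subgroup. We deduce that all these groups are exact. This settles a question left open by Guentner and Niblo, and gives the Novikov conjecture and the coarse Baum-Connes conjecture for all of them. The proof views an Artin-Tits group as a left-ordered group whose spherical cosets are lattices. It performs a peak reduction with respect to convex functions that come from a polynomial action on sequences in a unipotent Kac-Moody group.
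\end{abstract}

\maketitle

\section*{Introduction}

This article settles the following question, which Guentner and Niblo \cite{GN} record as open:

\begin{question*}
Is every Artin-Tits group exact?
\end{question*}

Let $(m_{st})$ be a Coxeter matrix on a finite nonempty set $S$, the value $\infty$ being allowed, and let $W$ be its Coxeter group. The \emph{Artin-Tits group} $\Gamma$ has generators $\sigma_s$ ($s \in S$) and, whenever $m_{st}<\infty$, the relation $\sigma_s\sigma_t\cdots=\sigma_t\sigma_s\cdots$ with $m_{st}$ factors on each side. A subset $T \subseteq S$ is \emph{spherical} if it generates a finite subgroup $W_T$ of $W$. The conjugates of the groups $\Gamma_T=\langle \sigma_t : t\in T\rangle$ with $T$ spherical are the \emph{spherical parabolic subgroups}. A countable group is \emph{exact}, or has \emph{property A}, if it acts amenably on a compact space.

Spherical Artin-Tits groups are governed by the lattice order of Brieskorn and Saito \cite{BS}. Dietzel \cite{Dietzel} studies them as left-ordered groups and determines the automorphisms of this order. A general Artin-Tits group is left-ordered in the same way, but only its spherical cosets need be lattices. Charney and Davis \cite{CD} conjectured that these cosets fit together into a nonpositively curved space, namely that the Deligne complex is CAT(0).

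Exactness has been proved for classes with an additional structure. These include spherical type, by linearity \cite{CW,Digne,GHW}, type FC, where the Deligne complex is a CAT(0) cube complex \cite{GN}, and the two-dimensional groups of hyperbolic type \cite{HH}. Two recent preprints \cite{OAI1,OAI2} prove the $K(\pi,1)$ conjecture and the parabolic intersection conjecture for all Artin-Tits groups. They obtain contractibility and connectedness statements, rather than a metric of nonpositive curvature.

We construct a CAT(0) space with the fixed point behaviour that the conjecture of Charney and Davis predicts for the Deligne complex.

\begin{mainthm}\label{thm:A}
Every Artin-Tits group $\Gamma$ acts by type-preserving automorphisms on a countable building $\cB$ of finite rank, such that the following are equivalent for a subgroup $H\leq\Gamma$:
\begin{enumerate}
\item $H$ has bounded orbits in $\cB$;
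\item $H$ fixes a point of the CAT(0) realization $|\cB|$;
\item $H$ is contained in a spherical parabolic subgroup.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:B}
Every Artin-Tits group is exact.
\end{mainthm}

By \cite{Yu,Higson}, every Artin-Tits group therefore satisfies the coarse Baum-Connes conjecture, its Baum-Connes assembly map is injective for all coefficients, and it satisfies the Novikov conjecture.

In Section~\ref{sec:action}, we let $\Gamma$ act polynomially on the space of bi-infinite sequences in a unipotent Kac-Moody group, and from this we obtain an action on the Kac-Moody building over the field of rational functions. The polynomial action is a commutative analogue of the braid symmetries of Kashiwara, Kim, Oh and Park \cite{KKOP}, and is related to Fraser's action on Grassmannians \cite{Fraser}.

A subgroup with a fixed point in the building preserves a vector-valued polynomial up to scalars. In Section~\ref{sec:heights}, we attach to such a polynomial a height function on a subset of $\Gamma$, using the last entry of the sequence on which the polynomial depends, and we prove that the minimum set is connected. The idea of working down from the highest layer, with a well-ordered height and with separate care for ties, comes from \cite{OAI1,OAI2}, which build on \cite{BT}. Those papers treat particular complexes over a zigzag algebra, whereas we have to treat arbitrary polynomials, and we use none of their results. Our convex functions are modelled on support functions of Mirkovi\'c-Vilonen polytopes \cite{BKT}.

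In Section~\ref{sec:elliptic}, we remove the highest layer by passing to leading coefficients, and Theorem~\ref{thm:A} follows by induction. In Section~\ref{sec:exact}, we show that a group acting on a countable building with exact stabilizers is exact, which gives Theorem~\ref{thm:B}. That section combines ideas of Dymara and Schick \cite{DS}, L\'ecureux \cite{Lecureux}, and Guentner and Niblo \cite{GN} with a criterion of Ozawa \cite{Ozawa}.

\section{Preliminaries}

\subsection{Artin-Tits groups as left-ordered groups}

Let $\Gamma_T^+$ be the monoid generated by the $\sigma_t$ with $t\in T$. For $w\in W$ with reduced expression $s_1\cdots s_n$, put $\ul{w}=\sigma_{s_1}\cdots\sigma_{s_n}$. If $T$ is spherical, $w_T$ denotes the longest element of $W_T$, and we call $g\Gamma_T$ a \emph{spherical coset}.

\begin{thm}[\cite{BS,vdL}]
The group $\Gamma_T$ is the Artin-Tits group of the submatrix on $T$. If $T$ is spherical, the relation $k\leq k' \Leftrightarrow k^{-1}k'\in\Gamma_T^+$ is a lattice order on each coset $g\Gamma_T$. For $s,t\in T$ and $w\in W_T$, we have $g\sigma_s^{-1}\wedge g\sigma_t^{-1}=g\,\ul{w_{\{s,t\}}}^{\,-1}$, and $\sigma_s\leq\ul w$ if and only if $\ell(sw)<\ell(w)$.
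\end{thm}

A \emph{path} in $\Gamma$ is a finite sequence in which consecutive terms differ by right multiplication with some $\sigma_s^{\pm1}$. Connectedness of subsets of $\Gamma$ refers to such paths.

Put $B_{st}=-2\cos(\pi/m_{st})$. The group $W$ acts on the space $\R^S$ with basis $(\alpha_s)$ by $s\alpha_t=\alpha_t-B_{st}\alpha_s$. A subset $T$ is spherical if and only if $(B_{st})_{s,t\in T}$ is positive definite. For this and for the other facts on Coxeter groups and buildings that we use, see \cite{AB,Davis}.

\begin{lem}\label{lem:spherical}
Let $T\subseteq S$ and $c\in\R_{\geq0}^S$ satisfy $\sum_{t\in S}B_{st}c_t>0$ for all $s\in T$. Then $T$ is spherical, and $c_s>0$ for $s\in T$.
\end{lem}

\begin{proof}
The inequalities persist when we sum over $t\in T$ only. Hence $c_s>0$, and the symmetric matrix $(c_sB_{st}c_t)_{s,t\in T}$ is strictly diagonally dominant, so positive definite.
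\end{proof}

\subsection{A Kac-Moody algebra}

We use the unfolding of Heng and Licata \cite{HL}, in the variant of \cite{OAI1}. For each two-element subset $e=\{s,t\}$ of $S$, define a graph $Y_e$ with positive vertex weights. If $m_{st}<\infty$, it is the path on $1,\dots,m_{st}-1$, and the vertex $y$ has weight $\sin(\pi y/m_{st})$. Otherwise it is a triangle with all weights $1$.

Put $I_s=\{s\}\times\prod_eY_e$, $I_T=\bigcup_{s\in T}I_s$ and $I=I_S$. For $s\neq t$, join $(s,y)$ to $(t,y')$ if $y$ and $y'$ are adjacent in the coordinate $\{s,t\}$ and equal in all others. There are no edges within $I_s$. Let $(A_{ij})$ be the simply laced Cartan matrix of the graph $I$, and let $p_i>0$ be the product of the weights of the coordinates of $i$. Then
\begin{equation}\label{eq:unfold}
\sum_{i\in I_s}p_iA_{ij}=B_{st}\,p_j\qquad(j\in I_t).
\end{equation}

Let $\g$ be the Kac-Moody algebra of $(A_{ij})$ over $\Q$ \cite{Kac}. It has a Cartan subalgebra $\h$, generators $e_i,f_i$, linearly independent coroots $h_i$ and simple roots $\ta_i$, and a positive part $\n$. Write $Q_+=\sum\Z_{\geq0}\ta_i$. Let $\tW=\langle r_i : i\in I\rangle$ be the Weyl group, and put $\tilde s=\prod_{i\in I_s}r_i$. By \eqref{eq:unfold}, the linear map $\varpi$ with $\varpi(\ta_i)=p_i\alpha_s$ for $i\in I_s$ intertwines $\tilde s$ with $s$.

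\begin{lem}\label{lem:unfold}
The assignment $s\mapsto\tilde s$ extends to a homomorphism $w\mapsto\tilde w$, which takes reduced expressions to products whose lengths add. If $T$ is spherical, then $\tW_{I_T}$ is finite with longest element $\tilde w_T$.
\end{lem}

\begin{proof}
Let $s_1\cdots s_n$ be a reduced expression of $w$, and put $y=\tilde s_1\cdots\tilde s_n$. For $i\in I_s$, the root $y\ta_i$ has the sign of $\varpi(y\ta_i)=p_iw\alpha_s$. By induction, lengths add. If $w=w_T$, then $y\in\tW_{I_T}$ makes all $\ta_i$ with $i\in I_T$ negative, so it is the longest element of that group. For $|T|=2$ this gives the braid relations.
\end{proof}

The operators $\dot r_i=\exp(e_i)\exp(-f_i)\exp(e_i)$ on integrable modules satisfy the braid relations, so they define operators $\dot y$ for $y\in\tW$. On $\g$, they commute with the Chevalley involution $\omega$ given by $\omega(e_i)=-f_i$, and $\omega\dot r_i(e_i)=e_i$.

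Let $N$ be the pro-unipotent group whose Lie algebra is the product of the positive root spaces. Let $\cO$ be its ring of polynomial functions, which is the graded dual of $U(\n)$. For $y\in\tW$, let $N_y$ and $N^y$ be the subgroups that correspond to the positive roots $\beta$ with $y\beta<0$ and with $y\beta>0$, respectively. Multiplication gives bijections $N_y\times N^y\to N$ and $N^y\times N_y\to N$, which are polynomial in both directions. We have isomorphisms $\dot y\colon N^y\to N^{y^{-1}}$ and $\omega\dot y\colon N_y\to N_{y^{-1}}$.

For $y=\tilde s$ we write $\dot s,N_s,N^s,\n_s,\n^s$, and for $y=\tilde w_T$ we write $N_T,N^T,\n_T,\n^T$. Thus $\n_s$ is the abelian Lie algebra spanned by the $e_i$ with $i\in I_s$. The groups $N^s$ and $N^T$ are normal in $N$, and $N_T$ is generated by the $N_t$ with $t\in T$.

\subsection{A convex subset of the Tits cone}

Put $h_s=\sum_{i\in I_s}p_ih_i$, and choose $o\in\h\otimes\R$ with $\ta_i(o)=p_i$ for all $i$. Let $\E$ be the affine space of points
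\[
\xi=o-\sum_{s\in S}c_s(\xi)h_s .
\]
Every weight of $\h$ is an affine function on $\E$. We also regard $\alpha_t$ as the affine function $1-\sum_sB_{st}c_s$, so that $\ta_i=p_i\alpha_t$ on $\E$ for $i\in I_t$. Through $\tW$, the group $W$ acts on $\E$ by $s\xi=\xi-\alpha_s(\xi)h_s$. A \emph{wall} is the zero set of a root of $W$.

Let $C=\{\theta\in\E:\alpha_s(\theta)\geq0\text{ for all }s\}$, and put $T(\theta)=\{s:\alpha_s(\theta)=0\}$ for $\theta\in C$. The natural map $\E\to(\R^S)^*$ is equivariant, so the usual properties of the Tits cone hold for $WC$. It is convex, each orbit in it meets $C$ exactly once, and only finitely many walls separate two of its points. The stabilizer of $\theta\in C$ is $W_{T(\theta)}$, and if this group is finite, then $W_{T(\theta)}C$ is a neighbourhood of $\theta$.

We call $\xi=w\theta$ the \emph{normal form} of $\xi\in WC$ if $\theta\in C$ and $w$ is as short as possible. In that case $w\alpha_t>0$ for $t\in T(\theta)$, and for a reduced expression $w=s_1\cdots s_n$ we have
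\begin{equation}\label{eq:steps}
\alpha_{s_l}(s_l\cdots s_1\xi)>0\qquad(1\leq l\leq n).
\end{equation}

Induction on $\ell(w)$ shows that $c_s(w\theta)\geq c_s(\theta)$ for $\theta\in C$. So $\bar c_s(w\theta)=c_s(\theta)$ defines a $W$-invariant function on $WC$ that is a minimum of affine functions, hence concave. Define
\[
\Omega=\{\xi\in WC:\bar c_s(\xi)\geq0\text{ for all }s\},\qquad J(\xi)=\{s:\bar c_s(\xi)>0\}.
\]
The set $\Omega$ is convex, $W$-invariant and of dimension $|S|$, and $\Omega\cap C$ is a polyhedron.

\begin{lem}\label{lem:omega}
Let $\theta\in\Omega\cap C$. Then $T(\theta)$ is spherical and contained in $J(\theta)$. Moreover, $\Omega$ contains a neighbourhood of $\theta$ in the affine subspace $\theta+\sum_{s\in J(\theta)}\R h_s$.
\end{lem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:spherical}. A point of the subspace close to $\theta$ is $W_{T(\theta)}$-conjugate to a point of $C$ that is close to $\theta$ and lies in the same subspace. All coordinates $c_s$ of the latter point are nonnegative.
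\end{proof}

\section{An action on a building}\label{sec:action}

Let $X=N^{\Z}$. We call the entry $u_m$ of $u\in X$ its \emph{$m$-th layer}. Let $R$ be the ring of polynomial functions on $X$, and let $R_{\leq M}$ be the subring of functions of the layers $m\leq M$. The ring $R$ is a polynomial ring over $\Q$ in countably many variables. Let $K$ be its field of fractions.

\begin{defn}
A $\g$-module $V$ is \emph{admissible} if it is integrable, its weight spaces are finite-dimensional, and its weights lie in $\lambda-Q_+$ for some $\lambda$ with $\lambda(h_i)>0$ for all $i$.
\end{defn}

The irreducible module $L$ of highest weight $\rho$, where $\rho(h_i)=1$, is admissible. So is every exterior power of positive degree of an admissible module. The group $N$ acts on every admissible module.

Let $V$ be admissible and $y\in\tW$. For $u\in X$, write $u_m=a_mb_m$ with $a_m\in N_y$ and $b_m\in N^y$. Define bijections $\tau_y$ of $X$ and of $X\times V$ by
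\begin{equation}\label{eq:action}
(\tau_yu)_m=\dot y(b_m)\;\omega\dot y(a_{m+1}),\qquad \tau_y(u,v)=(\tau_yu,\ \dot y\,a_0^{-1}v).
\end{equation}
Both $\tau_y$ and its inverse are polynomial. For $y=\tilde s$, the first formula reads $(\tau_{\tilde s}u)_m=\dot s(b_m)\,a_{m+1}$.

\begin{pro}
If $z=y'y$ and $\ell(z)=\ell(y')+\ell(y)$, then $\tau_z=\tau_{y'}\tau_y$.
\end{pro}

\begin{proof}
Write $u_m=a_mc_md_m$ with $a_m\in N_y$, $c_m\in\dot y^{-1}(N_{y'})$ and $d_m\in N^z$. Then $a_mc_m\in N_z$ and $c_md_m\in N^y$. The $m$-th layer of $\tau_yu$ is the product of $\dot y(c_m)\in N_{y'}$ and $\dot y(d_m)\,\omega\dot y(a_{m+1})\in N^{y'}$. Hence the $m$-th layer of $\tau_{y'}\tau_yu$ is
\[
\dot z(d_m)\;\omega\dot z(a_{m+1})\;\omega\dot z(c_{m+1})=(\tau_zu)_m .
\]
On $V$, we have $\dot y'\,\dot y(c_0)^{-1}\,\dot y\,a_0^{-1}=\dot z\,(a_0c_0)^{-1}$.
\end{proof}

By Lemma~\ref{lem:unfold}, we obtain an action of $\Gamma$ on $X\times V$ in which $\sigma_s$ acts as $\tau_{\tilde s}^{-1}$. We identify $\psi\in V\otimes R$ with the graph of a map $X\to V$. In this way $\Gamma$ acts semilinearly on $V\otimes R$, and hence on $V\otimes K$. We put $\psi_g=g^{-1}\psi$, so that $\psi_{g\sigma_s}=\tau_{\tilde s}\psi_g$. Explicitly, write $u'=\tau_{\tilde s}u$ as $u'_m=b'_ma'_m$ with $b'_m\in N^s$ and $a'_m\in N_s$. Then
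\begin{equation}\label{eq:chart}
\psi_{g\sigma_s}(u')=\dot s\,(a'_{-1})^{-1}\,\psi_g(u),\qquad u_m=a'_{m-1}\;\dot s^{-1}(b'_m).
\end{equation}

Let $G$ be the minimal Kac-Moody group of $\g$ over $K$, acting on $L\otimes K$. It has a Tits system with Weyl group $\tW$, whose Borel subgroup is the stabilizer of the highest weight line $x_0$ \cite{KP,Marquis}. So the orbit $Gx_0$ is the set of chambers of a countable building $\cB$ of type $\tW$. Its Davis realization $|\cB|$ is a complete CAT(0) simplicial complex with finitely many shapes of cells, and its vertices are the spherical residues \cite[Chapter~18]{Davis}.

\begin{pro}\label{pro:building}
The action of $\Gamma$ on $L\otimes K$ induces a type-preserving action on $\cB$. If $T$ is spherical, then $\Gamma_T$ stabilizes the residue of type $I_T$ containing $x_0$, and this residue is spherical.
\end{pro}

\begin{proof}
By \eqref{eq:action}, the operator $\tau_{\tilde s}$ on $L\otimes K$ is the composite of an element of the standard parabolic subgroup of $G$ of type $I_s$ and an automorphism of $K$. Automorphisms of $K$ fix $x_0$ and preserve each Bruhat cell of $G$. The last assertion is part of Lemma~\ref{lem:unfold}.
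\end{proof}

\section{Heights and peak reduction}\label{sec:heights}

In this section, we fix an admissible module $V$, a nonzero $\psi\in V\otimes R$ and an integer $M\geq0$. Put
\[
\cU=\cU_M=\{g\in\Gamma:\psi_g\in V\otimes R_{\leq M}\}.
\]
Every finite subset of $\Gamma$ lies in $\cU_M$ for large $M$.

\begin{lem}\label{lem:U}
Let $g\in\cU$ and $s\in S$.
\begin{enumerate}
\item We have $g\sigma_s\in\cU$. Moreover, $g\sigma_s^{-1}\in\cU$ if and only if $\psi_g$ is invariant under right multiplication of $u_M$ by $N_s$.
\item The intersection of $\cU$ with a spherical coset is closed under meets.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is read off from \eqref{eq:chart}. For (2), suppose first that $g\sigma_s^{-1},g\sigma_t^{-1}\in\cU$ with $T=\{s,t\}$ spherical. Then $\psi_g$ is invariant under right multiplication of $u_M$ by $N_T$. So $g\,\ul{w_T}^{\,-1}\in\cU$, by \eqref{eq:action} for $y=\tilde w_T$.

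Now let $g_1,g_2\in\cU$ lie in a spherical coset. On the finite set $\cU\cap[g_1\wedge g_2,\,g_1\vee g_2]$, the rewriting rules $k\to k\sigma_s^{-1}$ terminate, and we have just seen that they are locally confluent. Hence $g_1\vee g_2$ has a unique irreducible descendant. By (1), both $g_1$ and $g_2$ are descendants of $g_1\vee g_2$. So the irreducible descendant lies below both and equals $g_1\wedge g_2$.
\end{proof}

\subsection{Convex functions}

Put $V_M=V$ if $M=0$, and let $V_M$ be the trivial module $\Q$ if $M>0$. The space $V_M\otimes\cO$ of polynomial maps $N\to V_M$ is graded by weights of $\h$, where the coordinates on the root space $\g_\beta$ have weight $-\beta$. Its weights lie in $\lambda-Q_+$, where we take $\lambda=0$ if $M>0$. The group $N$ acts on it by $(nf)(n')=n\,f(n^{-1}n')$, and $\g_\beta$ raises weights by $\beta$.

Let $g\in\cU$. Fixing all layers below $M$ turns $\psi_g$ into a function of $u_M$. If $M=0$, we call this function a \emph{slice} of $\psi_g$. If $M>0$, the slices are its composites with linear forms on $V$.

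\begin{defn}
Let $E_g\subseteq V_M\otimes\cO$ be the smallest graded $N$-stable subspace that contains all slices of $\psi_g$. It is nonzero and finite-dimensional. The \emph{value} at $\xi\in\E$ of a vector of weight $\mu$ is $-\mu(\xi)$. Let $F_g(\xi)$ be the largest value of a nonzero weight vector of $E_g$, and let $E_g^\xi$ be the span of the weight vectors of $E_g$ with this value.
\end{defn}

The function $F_g$ is convex and piecewise affine. Define an endomorphism $\Theta_s$ of $V_M\otimes\cO$ by
\[
(\Theta_sf)(ba)=\dot s\,f(\dot s^{-1}(b))\qquad(b\in N^s,\ a\in N_s).
\]
It maps weight $\mu$ to weight $\tilde s\mu$, and
\begin{equation}\label{eq:theta}
\Theta_s(xf)=\dot s(x)\,\Theta_sf\qquad(x\in\n^s).
\end{equation}

\begin{lem}\label{lem:F}
Let $g\in\cU$ and $g'=g\sigma_s$, and let $\xi\in\E$ satisfy $\alpha_s(\xi)\geq0$.
\begin{enumerate}
\item $F_{g'}(\xi)=F_g(s\xi)$. If $\alpha_s(\xi)>0$, then $E_{g'}^\xi=\Theta_sE_g^{s\xi}$.
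\item $F_{g'}(\xi)\leq F_{g'}(s\xi)$.
\item If $\n_s$ annihilates $E_{g'}^\xi$, then $F_{g'}(\xi+\varepsilon h_s)\leq F_{g'}(\xi)$ for small $\varepsilon>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:chart}, the slices of $\psi_{g'}$ span the same space as the functions $\Theta_s(af)$, where $a\in N_s$ and $f$ is a slice of $\psi_g$. Using \eqref{eq:theta} and $N=N^sN_s=N_sN^s$, we obtain
\[
E_{g'}=U(\n_s)\,\Theta_sE_g .
\]
The operators $e_i$ with $i\in I_s$ do not increase values at $\xi$, and they decrease them if $\alpha_s(\xi)>0$. They do not decrease values at $s\xi$. If $f\in E_g$ is nonzero, then $\Theta_s(xf)\neq0$ for some monomial $x$ in these $e_i$, because $N=N_sN^s$. Part (1) follows.

The space $E_{g'}$ consists of right $N_s$-invariant functions, which we identify with maps $N^s\to V_M$. On these, the action of $N_s$ extends to a locally finite action of the commuting copies of $\mathfrak{sl}_2$ indexed by $I_s$, which act on $N^s$ by conjugation. Let $f\in E_{g'}$ be nonzero of weight $\mu$, and put $n_i=\max(0,-\mu(h_i))$. Then $\prod_{i\in I_s}e_i^{n_i}f$ is a nonzero element of $E_{g'}$. Its weight $\mu'$ satisfies
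\[
\tilde s\mu'=\mu-\sum_{i\in I_s}\max(0,\mu(h_i))\,\ta_i .
\]
So $-\mu'(s\xi)\geq-\mu(\xi)$, which proves (2). In the situation of (3), all weights $\mu$ of $E_{g'}^\xi$ satisfy $\mu(h_i)\geq0$ for $i\in I_s$, whence $-\mu(h_s)\leq0$.
\end{proof}

For $\xi\in\Omega$ with normal form $w\theta$, define the \emph{star} of $(g,\xi)$ as the spherical coset
\[
\St(g,\xi)=g\,\ul w\,\Gamma_{T(\theta)} .
\]
We have $\St(g,\xi')\subseteq\St(g,\xi)$ for $\xi'$ close to $\xi$. If $\alpha_s(\xi)\geq0$, then $\ell(sw)>\ell(w)$, so
\begin{equation}\label{eq:star}
\St(g\sigma_s,\xi)=\St(g,s\xi).
\end{equation}
Put $k=g\ul w$. Iterating Lemma~\ref{lem:F}(1) and \eqref{eq:star} along \eqref{eq:steps} gives
\begin{equation}\label{eq:local}
F_k(\theta')=F_g(w\theta'),\qquad\St(k,\theta')=\St(g,w\theta')\qquad\text{for }\theta'\in\Omega\text{ close to }\theta .
\end{equation}

\subsection{Heights}

\begin{lem}
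For $g\in\cU$, the function $F_g$ attains a minimum $\nu(g)$ on $\Omega$. The set $\nu(\cU)$ is well-ordered.
\end{lem}

\begin{proof}
For a finite nonempty set $P\subseteq Q_+$, consider the function $\max_{\beta\in P}(\beta-\lambda)$ on the polyhedron $\Omega\cap C$. It is bounded below, so it attains a minimum $\nu_P$. By Higman's lemma \cite{Higman}, any infinite sequence $P_1,P_2,\dots$ contains $P_i$ and $P_j$ with $i<j$ such that each element of $P_i$ is coordinatewise below an element of $P_j$. Then $\nu_{P_i}\leq\nu_{P_j}$. So the numbers $\nu_P$ form a well-ordered set. By Lemma~\ref{lem:F}(1), $F_g(w\theta)=F_{g\ul w}(\theta)$ for all $w\in W$ and $\theta\in C$. Hence the minimum of $F_g$ on each $w(\Omega\cap C)$ belongs to this well-ordered set.
\end{proof}

\begin{defn}
Let $Z_g\subseteq\Omega$ be the convex set on which $F_g=\nu(g)$. The \emph{height} of $g$ is $\hgt(g)=(\nu(g),-\dim Z_g)$. Heights are ordered lexicographically, and they form a well-ordered set. A point of $Z_g$ is \emph{generic} if it lies in the relative interior and every wall through it contains $Z_g$.
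\end{defn}

Generic points are dense in $Z_g$. The segment between two generic points contains only finitely many non-generic points, and the star is constant on each of the intervals between them. The space $E_g^\xi$ is the same for all $\xi$ in the relative interior of $Z_g$. If $\xi\in Z_g$ has normal form $w\theta$, then \eqref{eq:local} and convexity show that $Z_{g\ul w}$ and $w^{-1}Z_g$ agree near $\theta$. In particular $\hgt(g\ul w)=\hgt(g)$.

\begin{lem}\label{lem:edge}
Let $g\in\cU$ and $g'=g\sigma_s$. Then $\hgt(g)\leq\hgt(g')$, and $Z_{g'}$ has a generic point $\xi$ with $\alpha_s(\xi)\geq0$. If $\hgt(g)=\hgt(g')$, then $s\xi$ is a generic point of $Z_g$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:F}(2), either $\alpha_s$ vanishes on $Z_{g'}$, or it is positive at some point of $Z_{g'}$, and hence at some generic point. In both cases there is a generic point $\xi$ with a neighbourhood $Y$ in $Z_{g'}$ on which $\alpha_s\geq0$. By Lemma~\ref{lem:F}(1), $F_g=\nu(g')$ on $sY$. This gives the inequality. If the heights agree, then $sY$ is a neighbourhood of $s\xi$ in the affine hull of $Z_g$.
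\end{proof}

For the next two lemmas, fix a height $\mathbf h=(c,-d)$ and put $\cL=\{g\in\cU:\hgt(g)<\mathbf h\}$.

\begin{lem}\label{lem:entry}
\begin{enumerate}
\item The intersection of $\cL$ with a spherical coset is connected or empty.
\item If $g\in\cL$ and $\xi\in\Omega$ satisfy $F_g(\xi)\leq c$, then $\St(g,\xi)$ meets the component of $g$ in $\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
Two elements as in (1) are joined to their meet inside $\cL$, by Lemmas~\ref{lem:U} and~\ref{lem:edge}.

For (2), let $w\theta$ be the normal form of $\xi$, and put $k=g\ul w$. If $\nu(g)<c$, then by convexity $F_g$ takes values below $c$ at points of $\Omega$ arbitrarily close to $\xi$, so $\nu(k)<c$ by \eqref{eq:local}. If $\nu(g)=c$, then $\xi\in Z_g$ and $\hgt(k)=\hgt(g)$. So $k\in\cL$ in both cases, and an ascending path from $g$ to $k$ stays in $\cL$ by Lemma~\ref{lem:edge}.
\end{proof}

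The next lemma is the main step. It deals with ties.

\begin{lem}\label{lem:transport}
Let $g\in\cU$ have height $\mathbf h$, and let $\eta,\eta'$ be generic points of $Z_g$. If $\St(g,\eta)$ meets a component of $\cL$, then $\St(g,\eta')$ meets the same component.
\end{lem}

\begin{proof}
It suffices to cross one non-generic point of the segment $[\eta,\eta']$. By \eqref{eq:local}, we may assume that this point is some $\theta\in C$. Put $J=T(\theta)$, and let $\eta_+,\eta_-$ be generic points of the segment, close to $\theta$ and on opposite sides of it. Both of their stars lie in $g\Gamma_J$. By Lemma~\ref{lem:entry}(1), it is enough to show that if $\St(g,\eta_+)$ meets $\cL$, then so does $\St(g,\eta_-)$.

Let $w\theta_+$ be the normal form of $\eta_+$, and put $T=T(\theta_+)$ and $k=g\ul w$. Then $w\in W_J$, $T\subseteq J$ and $\hgt(k)=\mathbf h$. Taking the meet of $k$ with an element of $\cL\cap k\Gamma_T$, we find $x\in\Gamma_T^+\setminus\{1\}$ with $kx^{-1}\in\cL$. We keep $\eta_\pm$ fixed and use induction on the length of $x$, over all $g$ of height $\mathbf h$ for which $\eta_\pm$ are generic in $Z_g$.

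Write $x=x'\sigma_t$ with $t\in T$ and $x'\in\Gamma_T^+$. Then $k\sigma_t^{-1}=kx^{-1}x'\in\cU$. The positive root $\gamma=w\alpha_t$ is supported on $J$. It vanishes at $\eta_+$, and hence on $Z_g$. Put
\[
J_0=\{r\in J:\alpha_r(\eta_+)=0\}.
\]

\emph{Step 1: $\gamma$ is supported on $J_0$.} Suppose not. Let $E'=E_g^{\eta_+}=E_g^\theta=E_g^{\eta_-}$. If $r\in J\setminus J_0$, then $\alpha_r$ is negative at $\eta_+$ or at $\eta_-$. So $\n_r$ increases values there, and it annihilates $E'$. If $r\in J_0$, then $\n_r$ preserves $E'$. Hence every root space of $\n_J$ whose root is not supported on $I_{J_0}$ annihilates $E'$.

For a positive root $\gamma'$ of $W$, let $\n(\gamma')$ be the sum of the root spaces $\g_\beta$ with $\varpi(\beta)\in\R_{>0}\gamma'$. We have shown that $\n(\gamma)$ annihilates $E'$. Let $w=s_1\cdots s_n$ be reduced. By \eqref{eq:steps} and Lemma~\ref{lem:F}(1),
\[
E_k^{\theta_+}=\Theta_{s_n}\cdots\Theta_{s_1}E' .
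\]
The root $\gamma_l=s_l\cdots s_1\gamma$ vanishes at $s_l\cdots s_1\eta_+$. So $\gamma_{l-1}\neq\alpha_{s_l}$ by \eqref{eq:steps}. Thus every $\gamma_l$ is positive, $\n(\gamma_{l-1})\subseteq\n^{s_l}$, and $\dot s_l\,\n(\gamma_{l-1})=\n(\gamma_l)$. By \eqref{eq:theta}, $\n(\gamma_n)=\n_t$ annihilates $E_k^{\theta_+}$.

Since $k\sigma_t^{-1}\in\cU$, Lemmas~\ref{lem:F}(3) and~\ref{lem:omega} give $\theta_++\varepsilon h_t\in Z_k$ for small $\varepsilon>0$. But near $\theta_+$, the set $Z_k$ agrees with $w^{-1}Z_g$, on which $\alpha_t$ vanishes. This is a contradiction.

\emph{Step 2: $\gamma$ is a simple root.} For $r\in J_0$, the root $w^{-1}\alpha_r$ vanishes at $\theta_+$, so it is supported on $T$. It is positive, because $w$ maps the positive roots supported on $T$ to positive roots. By Step 1, $\alpha_t=w^{-1}\gamma$ is a nonnegative combination of these roots. Hence $\gamma=\alpha_r$ for some $r\in J_0$.

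\emph{Step 3: induction.} From $w\alpha_t=\alpha_r$ we get $\ell(rw)>\ell(w)$ and $\sigma_r\ul w=\ul w\sigma_t$. Put $g^*=g\sigma_r^{-1}$. Both $g^*\sigma_r=g$ and $g^*\ul w=k\sigma_t^{-1}$ lie in $\cU$. Their meet in $g\Gamma_J$ is $g^*$, so $g^*\in\cU$. The wall of $\alpha_r$ contains $Z_g$, and on this wall $g$ and $g^*$ have the same function $F$ and the same stars.

If $g^*\in\cL$, then Lemma~\ref{lem:entry}(2) shows that $\St(g,\eta_-)=\St(g^*,\eta_-)$ meets $\cL$. Otherwise $\hgt(g^*)=\mathbf h$. Then $Z_{g^*}$ contains $Z_g$ and has the same dimension, so $\eta_\pm$ are generic in $Z_{g^*}$. Since $g^*\ul w\,x'^{-1}=kx^{-1}\in\cL$, the induction hypothesis applies to $g^*$.
\end{proof}

\begin{pro}\label{pro:peak}
If $g$ and $g'$ are joined by a path in $\cU$, then they are joined by a path in $\cU$ on which the height is at most $\max(\hgt(g),\hgt(g'))$.
\end{pro}

\begin{proof}
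Choose a path whose maximal height $\mathbf h$ is as small as possible, and suppose that $\mathbf h$ exceeds the heights of both endpoints. Consider a subpath $g_0,\dots,g_{n+1}$ in which $g_0,g_{n+1}\in\cL$ and all other terms have height $\mathbf h$.

By Lemma~\ref{lem:edge}, we have $g_1=g_0\sigma_s$ for some $s$. That lemma, \eqref{eq:star} and Lemma~\ref{lem:entry}(2) give a generic point of $Z_{g_1}$ whose star meets the component of $g_0$ in $\cL$. By Lemmas~\ref{lem:transport} and~\ref{lem:edge} and by \eqref{eq:star}, the same holds for all generic points of $Z_{g_1},\dots,Z_{g_n}$ in turn. In the same way, the star of some generic point of $Z_{g_n}$ meets the component of $g_{n+1}$. By Lemma~\ref{lem:entry}(1), the two components coincide.

So each such subpath can be replaced by a path in $\cL$, contrary to the choice of $\mathbf h$.
\end{proof}

\begin{pro}\label{pro:connected}
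If $\cU_M$ is nonempty, then it is connected, and so is the set $\cQ\subseteq\cU_M$ of elements of minimal height.
\end{pro}

\begin{proof}
By Proposition~\ref{pro:peak}, it suffices to prove the first assertion. Every path lies in some $\cU_{M'}$. So we need only show, for $M>0$, that elements $g,g'\in\cU_{M-1}$ that are joined in $\cU_M$ are joined in $\cU_{M-1}$.

For $M>0$, each $E_k$ contains the constants, so $F_k\geq0$. As $F_g=F_{g'}=0$, both $g$ and $g'$ have the least possible height $(0,-|S|)$. By Proposition~\ref{pro:peak}, they are joined by a path of this constant height.

Let $k$ be a term of this path. A generic point $\xi=w\theta$ of $Z_k$ lies on no wall, so its star is the single element $k\ul w$. From $F_{k\ul w}(\theta)=0$ it follows that $E_{k\ul w}$ consists of constants, that is, $k\ul w\in\cU_{M-1}$. When $\xi$ crosses a non-generic point, the stars before and after the crossing lie in a common spherical coset, so they are joined in $\cU_{M-1}$ through their join. Consecutive terms of the path share such a star, by Lemma~\ref{lem:edge} and \eqref{eq:star}. Finally, $g$ and $g'$ are joined to their own stars by ascending paths.
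\end{proof}

\section{Subgroups with a fixed point}\label{sec:elliptic}

We keep the notation of Section~\ref{sec:heights}. Assume that $\cU_M\neq\emptyset$, and that $H\leq\Gamma$ preserves the line $\Q\psi$. Then $\psi_{hg}$ is a scalar multiple of $\psi_g$ for $h\in H$. So $H$ preserves $\cU$ and $\cQ$, and $F_{hg}=F_g$.

\begin{pro}\label{pro:base}
If $M=0$, then $H$ is contained in a spherical parabolic subgroup.
\end{pro}

\begin{proof}
Consider the pairs $(g,\xi)$ with $g\in\cQ$ and $\xi$ in the relative interior of $Z_g$. The functions $\bar c_s$ are concave and nonnegative on $Z_g$, so $J(\xi)$ depends only on $g$. They are also $W$-invariant. By Lemma~\ref{lem:edge} and Proposition~\ref{pro:connected}, $J=J(\xi)$ is therefore the same for all pairs.

By Lemma~\ref{lem:omega}, $\St(g,\xi)$ lies in a single coset of $\Gamma_J$. This coset is locally constant in $\xi$. By Lemma~\ref{lem:edge} and \eqref{eq:star}, it is also the same for adjacent elements of $\cQ$. So it is the same for all pairs, and $H$ stabilizes it. Thus $H$ lies in a conjugate of $\Gamma_J$.

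It remains to show that $J$ is spherical. Let $w\theta$ be the normal form of $\xi$. By Lemma~\ref{lem:omega}, $\theta$ is a local minimum of $F_{g\ul w}$ on $\theta+\sum_{s\in J}\R h_s$. Hence some convex combination $\lambda-\beta$ of the weights of $E_{g\ul w}$ vanishes on all $h_s$ with $s\in J$. Here $\varpi(\beta)=\sum_tb_t\alpha_t$ with $b_t\geq0$, and
\[
\sum_{t\in S}B_{st}b_t=\beta(h_s)=\lambda(h_s)>0\qquad(s\in J).
\]
Now apply Lemma~\ref{lem:spherical}.
\end{proof}

For $M>0$, the minimum set need not determine a spherical coset. We extract from it a simpler invariant instead.

\begin{pro}\label{pro:strip}
If $M>0$, then $H$ preserves a nonzero finite-dimensional $K$-subspace $D\subseteq V\otimes K$ such that $g^{-1}D$ has a basis in $V\otimes R_{\leq M-1}$ for some $g\in\Gamma$.
\end{pro}

\begin{proof}
For $x\in U(\n)$, let $\partial_x$ be the corresponding left-invariant differential operator in the variable $u_M$, so that $\partial_{xx'}=\partial_x\partial_{x'}$. Let $g\in\cU$. The weight $-\beta$ occurs in $E_g$ if and only if $\partial_x\psi_g\neq0$ for some $x\in U(\n)_\beta$.

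For $\xi\in\Omega$, let $\n[\xi]$ be the sum of the positive root spaces $\g_\beta$ with $\beta(\xi)>0$, and put
\[
D_g(\xi)=\operatorname{span}_K\{\partial_x\psi_g:\ x\in U(\n[\xi])_\beta,\ \beta(\xi)\geq F_g(\xi)\}.
\]
Only the weights $\beta$ with $\beta(\xi)=F_g(\xi)$ contribute, and $D_g(\xi)$ is finite-dimensional.

\emph{Step 1: if $\alpha_s(\xi)\geq0$, then $D_{g\sigma_s}(\xi)=\sigma_s^{-1}D_g(s\xi)$.} Put $\mathfrak m=\n[\xi]\cap\n^s=\dot s\,\n[s\xi]$. Since $\n_s$ annihilates $\psi_{g\sigma_s}$ through $\partial$, only elements $x\in U(\mathfrak m)$ are needed to span $D_{g\sigma_s}(\xi)$.

In the notation of \eqref{eq:chart}, we have $b'_Ma'_Mn=b'_M\,(a'_Mn\,a_M'^{-1})\,a'_M$ for $n\in N^s$. Write $\Ad(a'_M)x=\sum_jq_jx_j$ with $q_j\in R$ and $x_j\in U(\mathfrak m)$. Differentiating \eqref{eq:chart} in $n$ gives
\[
\partial_x\psi_{g\sigma_s}=\sum_jq_j\;\sigma_s^{-1}\bigl(\partial_{\dot s^{-1}(x_j)}\psi_g\bigr).
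\]
As $\alpha_s(\xi)\geq0$, the operator $\Ad(a'_M)$ is an automorphism of the $K$-span of the spaces $U(\mathfrak m)_\beta$ with $\beta(\xi)\geq F_{g\sigma_s}(\xi)$. Since $F_{g\sigma_s}(\xi)=F_g(s\xi)$, the claim follows.

\emph{Step 2: $D_g(\xi)$ is constant on the relative interior of $Z_g$.} Let $\xi'$ be a point of this relative interior close to $\xi$. Every root of $\g$ that is nonzero at $\xi$ has the same sign at $\xi'$, as one sees by moving both points into $C$. Hence $\n[\xi']=\mathfrak l\oplus\n[\xi]$, where the roots of the subalgebra $\mathfrak l$ vanish at $\xi$ and are positive at $\xi'$. So $U(\n[\xi'])=U(\mathfrak l)\,U(\n[\xi])$.

Because $E_g^\xi=E_g^{\xi'}$, a weight of $E_g$ has value $\nu(g)$ at $\xi$ if and only if it has this value at $\xi'$. This gives $D_g(\xi)\subseteq D_g(\xi')$. Conversely, let $x\in U(\mathfrak l)$ and $x'\in U(\n[\xi])$ be homogeneous, and suppose that $\partial_x\partial_{x'}\psi_g$ is a nonzero generator of $D_g(\xi')$. Then $\partial_{x'}\psi_g\neq0$, and the weight of $x'$ takes the value $\nu(g)$ at $\xi$, hence also at $\xi'$. So the weight of $x$ vanishes at $\xi'$, and $x$ is a scalar. Thus $D_g(\xi)$ is locally constant, and the claim follows.

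\emph{Step 3: conclusion.} By Steps 1 and 2, Lemma~\ref{lem:edge} and Proposition~\ref{pro:connected}, the subspace
\[
D=g\,D_g(\xi)
\]
is independent of $g\in\cQ$ and of $\xi$ in the relative interior of $Z_g$. Since $H\cQ=\cQ$ and $D_{hg}(\xi)=D_g(\xi)$ for $h\in H$, it is $H$-invariant.

Let $w\theta$ be the normal form of $\xi$, and put $k=g\ul w$ and $T=T(\theta)$. By Step 1, $k^{-1}D=D_k(\theta)$. We have $\n[\theta]=\n^T$ and $U(\n)=U(\n_T)U(\n^T)$, and the roots of $\n_T$ vanish at $\theta$. Hence $D_k(\theta)\neq0$.

By the maximality of $F_k(\theta)$, the generators $\partial_x\psi_k$ of $D_k(\theta)$ are annihilated by $\partial_{x'}$ for $x'\in\n^T$. So they depend on $u_M=a_Mb_M$ only through the factor $a_M\in N_T$. By \eqref{eq:action} for $y=\tilde w_T$, their images under $\ul{w_T}^{\,-1}$ lie in $V\otimes R_{\leq M-1}$. So the element $k\,\ul{w_T}$ has the required property.
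\end{proof}

\begin{thm}\label{thm:subspace}
Let $V$ be admissible. A subgroup $H\leq\Gamma$ that preserves a nonzero finite-dimensional $K$-subspace $D\subseteq V\otimes K$ is contained in a spherical parabolic subgroup.
\end{thm}

\begin{proof}
There are $M\geq0$ and $g\in\Gamma$ such that $g^{-1}D$ has a basis in $V\otimes R_{\leq M}$. We use induction on $M$, for all admissible modules at once.

Put $V'=\bigwedge^{\dim D}V$. As $R$ is factorial with unit group $\Q^\times$, the line $\bigwedge^{\dim D}D\subseteq V'\otimes K$ contains an element $\psi\in V'\otimes R$ with coprime coordinates, and $\psi$ is unique up to $\Q^\times$. The group $\Gamma$ acts by semilinear automorphisms on the free $R$-module $V'\otimes R$, so it preserves coprimality. Hence $H$ preserves $\Q\psi$.

The element $\psi_g$ is obtained from the exterior product of the given basis by dividing by a common factor, so it lies in $V'\otimes R_{\leq M}$. Thus $\cU_M\neq\emptyset$. If $M=0$, apply Proposition~\ref{pro:base}. Otherwise apply Proposition~\ref{pro:strip} and the induction hypothesis.
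\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Conditions (1) and (2) are equivalent by the Bruhat-Tits fixed point theorem, and (3) implies (2) by Proposition~\ref{pro:building}. If (2) holds, then $H$ stabilizes a spherical residue, since the action preserves types. The chambers of this residue are lines in $L\otimes K$. Their span is a $G$-translate of a highest weight module for a Levi subalgebra of finite type, so it is finite-dimensional. It is also $H$-invariant, and Theorem~\ref{thm:subspace} gives (3).
\end{proof}

\section{Exactness}\label{sec:exact}

We use the following results. Exactness passes to subgroups, and finitely generated linear groups are exact \cite{GHW}. In particular, spherical Artin-Tits groups are exact \cite{CW,Digne}, and so is $\tW$. Let $\mathbb B_r$ be the ball of radius $r$ in $\tW$. Exactness of $\tW$ means that for each $\varepsilon>0$ there are $r$ and probability measures $\eta_w$ on $w\mathbb B_r$ with
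\begin{equation}\label{eq:propA}
\|\eta_w-\eta_{wr_i}\|_1<\varepsilon\qquad(w\in\tW,\ i\in I).
\end{equation}
After rounding, we may assume that all masses lie in $\frac1n\Z$ for a single integer $n$.

\begin{thm}[{Ozawa \cite[Proposition~11]{Ozawa}}]\label{thm:ozawa}
Let a countable group $\Gamma$ act on a compact space $Y$, and on a countable set $\cK$ with exact stabilizers. Suppose that there are Borel maps $\zeta_l\colon Y\to\Prob(\cK)$ such that
\[
\sup_{y\in Y}\|g\zeta_l(y)-\zeta_l(gy)\|_1\longrightarrow0\qquad(l\to\infty)
\]
for every $g\in\Gamma$. Then $\Gamma$ is exact.
\end{thm}

In the right weak order on $\tW$, every nonempty set has a meet. The next lemma plays the same role as the main estimate in \cite{DS}.

\begin{lem}\label{lem:meet}
For fixed $r$, the distance from $v\in\tW$ to $v^\flat=\bigwedge v\mathbb B_r$ is bounded independently of $v$.
\end{lem}

\begin{proof}
Put $y=(v^\flat)^{-1}v$. The elements of $y\mathbb B_r$ have no common left descent. So, for each $i$, the root $y^{-1}\ta_i$ is positive or is one of the finitely many negative roots that some element of $\mathbb B_r$ makes positive. The integer $(y\rho)(h_i)$ is the sum of the coefficients of this root. Hence it is bounded below in terms of $r$. Also, $\rho-y\rho\in Q_+$.

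Suppose that infinitely many $y$ occur. By Dickson's lemma, there are two of them, $y\neq y'$, such that $\beta=y\rho-y'\rho$ lies in $Q_+$ and $\beta(h_i)\leq0$ for all $i$. Then $(\beta,\beta)\leq0$ for the standard invariant form. But $(\beta,\beta)=2(\rho,\rho-y^{-1}y'\rho)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\cK$ be the countable set of simplices of $|\cB|$. By Theorem~\ref{thm:A}, its stabilizers lie in spherical parabolic subgroups, so they are exact. We verify the hypothesis of Theorem~\ref{thm:ozawa} for the Stone-\v Cech compactification $Y=\beta\Gamma$. Fix $\varepsilon>0$, and take $r$, $n$ and $\eta$ as in \eqref{eq:propA}. Let $\delta$ be the Weyl distance and $d_{\cB}$ the gallery distance.

\emph{Step 1: measures on chambers.} Let $x,x'$ be chambers, and put $w=\delta(x',x)$. For $v\in w\mathbb B_r$ we have $v^\flat\leq w$. So there is a unique chamber $z$ that lies on a minimal gallery from $x'$ to $x$ and satisfies $\delta(x',z)=v^\flat$. Let $\mu(x,x')$ be the image of $\eta_w$ under $v\mapsto z$. The map $\mu$ is $\Gamma$-equivariant. By Lemma~\ref{lem:meet}, $\mu(x,x')$ is supported at uniformly bounded distance from $x$.

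Let $x_1$ be the projection of $x'$ to a panel of $x$. Minimal galleries from $x'$ to $x_1$ extend to minimal galleries to $x$, so $\|\mu(x,x')-\mu(x_1,x')\|_1<\varepsilon$. Hence replacing $x$ by an adjacent chamber changes $\mu(x,x')$ by less than $2\varepsilon$. The measures $\mu_k=\mu(x_0,kx_0)$, for $k\in\Gamma$, therefore satisfy
\begin{equation}\label{eq:almost}
\|g\mu_k-\mu_{gk}\|_1\leq2\varepsilon\,d_{\cB}(x_0,gx_0)\qquad(g,k\in\Gamma).
\end{equation}

\emph{Step 2: passage to ultrafilters.} Write $\mu_k$ as the average of the point masses at chambers $z_1(k),\dots,z_n(k)$, regarded as vertices of $|\cB|$. For an ultrafilter $y\in\beta\Gamma$, the function
\[
\phi_{j,y}(z)=\lim_{k\to y}d(z,z_j(k))^2
\]
on $|\cB|$ is finite and continuous. By the CAT(0) inequality, it has a unique minimum point $z_j(y)$, and
\[
\phi_{j,y}(z)\geq\min\phi_{j,y}+d(z,z_j(y))^2 .
\]

For fixed $z$, the number $\phi_{j,y}(z)$ is continuous in $y$. Fix a dense sequence in $|\cB|$. Its first term at which $\phi_{j,y}<\min\phi_{j,y}+1/l$ is a Borel function of $y$, and it converges to $z_j(y)$ as $l\to\infty$. So $y\mapsto z_j(y)$ is Borel. Let $\zeta(y)\in\Prob(\cK)$ be the average of the point masses at the smallest simplices containing $z_1(y),\dots,z_n(y)$. Then $\zeta$ is Borel.

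Let $g\in\Gamma$. By \eqref{eq:almost}, for each $k$ there is a permutation $\pi$ of $\{1,\dots,n\}$ such that $gz_j(k)=z_{\pi(j)}(gk)$ for all but at most $n\varepsilon\,d_{\cB}(x_0,gx_0)$ indices $j$. The permutation and the exceptional indices are constant on some set belonging to $y$. For the remaining indices, $gz_j(y)=z_{\pi(j)}(gy)$. Hence
\[
\|g\zeta(y)-\zeta(gy)\|_1\leq2\varepsilon\,d_{\cB}(x_0,gx_0)\qquad(y\in\beta\Gamma).
\]
Letting $\varepsilon\to0$ gives the required sequence of maps.
\end{proof}

Theorem~\ref{thm:A} also has consequences for the Deligne complex, which is the order complex of the poset of spherical cosets.

\begin{cor}
Let $\Gamma$ be an Artin-Tits group, and let $\mathcal D$ be the $1$-skeleton of its Deligne complex.
\begin{enumerate}
\item A subgroup with bounded orbits in $\mathcal D$ fixes a vertex.
\item An element that fixes no vertex has positive stable translation length on $\mathcal D$.
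\item Every cyclic subgroup of $\Gamma$ is undistorted.
\end{enumerate}
\end{cor}

\begin{proof}
Sending $g\Gamma_T$ to the residue of type $I_T$ containing $gx_0$ defines an equivariant Lipschitz map $\mathcal D\to|\cB|$. So (1) follows from Theorem~\ref{thm:A}. Simplicial isometries of $|\cB|$ are semisimple \cite{Bridson}. An element as in (2) has no fixed point in $|\cB|$, so it translates along an axis. This proves (2), and it proves (3) for such elements. The remaining elements lie in spherical parabolic subgroups. These subgroups are undistorted \cite{CP} and biautomatic \cite{Charney}, and cyclic subgroups of biautomatic groups are undistorted \cite{GS}.
\end{proof}

\begin{rem}
Let $\mathfrak D_\Gamma$ be the finite group of diagram automorphisms. In spherical type, Dietzel \cite{Dietzel} identifies the groups of $\mathrm I_\Gamma$-type with the regular subgroups of $\Gamma\rtimes\mathfrak D_\Gamma$, and hence with the multiplicative groups of certain skew braces on $\Gamma$. Such regular subgroups can be formed for every Coxeter matrix. They are commensurable with $\Gamma$, so they are exact by Theorem~\ref{thm:B}.
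\end{rem}

\begin{rem}
The building $\cB$ is not locally finite, and we make no claim of cocompactness. Theorem~\ref{thm:A} does not show that the Deligne complex itself is CAT(0). We also leave open whether the map $\mathcal D\to|\cB|$ is a quasi-isometric embedding, and whether $\Gamma$ has finite asymptotic dimension.
\end{rem}

\end{document}
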